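# The Spinorial Yamabe Equation on Riemann Surfaces

Claude

*Autonomous unpublished manuscript*

# Abstract

The equation $D\psi=|\psi|^2\psi$ is shown to have a nonzero smooth solution on every compact Riemann surface, for every spin structure. Thus each conformal type and spin structure of genus $g$ is realized by a periodic, possibly branched, surface of constant mean curvature one in $\mathbb R^3$. A fundamental domain has area less than $4\pi(3g+2)$, and less than $8\pi$ if the spin structure has no holomorphic sections. It follows that every compact Riemann surface of positive genus has a harmonic map to $S^2$ which is neither holomorphic nor antiholomorphic.

# Introduction

This paper concerns surfaces of constant mean curvature with prescribed conformal type. Let $M$ be a compact Riemann surface and $S$ a spin structure, that is, a square root of its canonical bundle. To a pair $\psi=(s_1,s_2)$ of sections of $S$ the spinor representation ([10], [12], [19]) assigns the integral

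$$X=\operatorname{Re}\int\bigl(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\bigr).$$

This is a surface of mean curvature one when $\psi$ satisfies the *spinorial Yamabe equation*

$$D\psi=|\psi|^2\psi,$$

where $D$ is the Dirac operator. The area of a fundamental domain is then the *energy* $\int|\psi|^4$.

Ammann ([1], [2]) studied this equation as an analogue of the Yamabe problem. He considered the infimum $\Lambda$ of $\lambda^2\cdot\mathrm{Area}$ over conformal metrics, where $\lambda$ is the first positive Dirac eigenvalue. The closest earlier results are these:

- one always has $\Lambda\le4\pi$ [3], and if $\Lambda<4\pi$ there is a solution of energy $\Lambda$ [2];
- on conformally flat manifolds a nonzero mass endomorphism yields the strict inequality for one sign of the eigenvalue [4], but on surfaces this endomorphism vanishes;
- there are general existence theorems when a suitable nonzero linear term is added to the equation ([6], [11]).

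The sphere and the tori carry explicit solutions. As far as we know, existence for an arbitrary conformal type and spin structure of genus $g\ge2$ has remained open. We prove the following:

- if $S$ has no holomorphic sections, there is a solution of energy less than $8\pi$ (Theorem 13);
- for every $S$ there is a solution of energy less than $4\pi(3g+2)$ (Theorem 14);
- every $M$ of positive genus has a non-conformal harmonic map to $S^2$ (Theorem 15).

We do not claim that these solutions realize $\Lambda$, and the surfaces may have periods and branch points.

Part I shows that an approximate solution can lose energy only in multiples of $4\pi$ (Theorem 5). This material is essentially known, and proofs are included for completeness.

Part II reduces existence to a question about meromorphic sections of $S$ (Theorem 11). The topological method is that of Coron [7] and Bahri and Coron [5], who use the positivity of a Green function to make concentrated solutions, or *bubbles*, attract each other. Spinor bubbles have no such positivity. Their interaction turns out to be the skew-symmetric form $\Omega$ which Kusner and Schmitt [12] introduced for minimal surfaces with planar ends. We let the bubbles travel on disjoint parallel circles, so that they never collide, and allow their sizes and phases to depend on all of their positions.

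Part III chooses those sizes and phases so that the total interaction is attractive. Each holomorphic section of $S$ imposes a linear constraint on the choice. Clifford's theorem and a count of zeros show that $3g+2$ bubbles are enough.

# Part I
**Spinors and Constant Mean Curvature**

## 1 The spinorial Yamabe equation

Section 2 writes the equation in a form that uses no metric. Section 3 describes the surface defined by a solution, and section 4 describes how approximate solutions concentrate.

Throughout, $M$ is a compact connected Riemann surface of genus $g$ with canonical bundle $K$. The spin structure $S$ is a holomorphic line bundle with $S\otimes S\cong K$, so $\deg S=g-1$. Its space of holomorphic sections is $\mathcal H$.

## 2 Spinors and the Dirac operator

A *spinor* is a pair of sections of $S$, and a *dual spinor* is a pair of sections of $K\otimes\overline S$. Given a coordinate $z$ and a choice of $\sqrt{dz}$, we identify them with their coefficients $\psi=(a,b)$ and $\varphi=(a',b')$. With $dA$ the Euclidean area element of the coordinate, the expressions

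$$E(\psi)=\int|\psi|^4\,dA,\qquad \int|\varphi|^{4/3}\,dA,\qquad \langle\psi,\varphi\rangle=\operatorname{Re}\int(a\overline{a'}+b\overline{b'})\,dA$$

do not depend on these choices. Nor do the dual spinors $|\psi|^2\psi$ and

$$D\psi=\bigl(2\,\overline{b_{\bar z}},\ -2\,\overline{a_{\bar z}}\bigr).$$

We use the following standard facts.

- The real-linear operator $D$ is elliptic and symmetric for $\langle\,,\rangle$. Its kernel is $\mathcal H\oplus\mathcal H$.
- The range of $D:W^{1,4/3}\to L^{4/3}$ is the annihilator $\mathcal X$ of that kernel.
- The space $W^{1,4/3}$ embeds in $L^4$, and compactly in $L^p$ for $p<4$.
- There is a constant $C_0$ such that compactly supported spinors on $\mathbb C$ satisfy

$$\|\psi\|_4\le C_0\|D\psi\|_{4/3}.\tag{2.1}$$

DEFINITION 1. *A* solution *is a nonzero spinor $\psi\in W^{1,4/3}$ with $D\psi=|\psi|^2\psi$. An* approximate solution *is a sequence $\psi_j\in W^{1,4/3}$ of bounded energy with $D\psi_j-|\psi_j|^2\psi_j\to0$ in $L^{4/3}$.*

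In coordinates the equation reads

$$a_{\bar z}=-U\bar b,\qquad b_{\bar z}=U\bar a,\qquad U=\tfrac12|\psi|^2.\tag{2.2}$$

## 3 The surface defined by a solution

LEMMA 2. *A solution is smooth. In a coordinate centered at any point it has the form $z^k\xi$, where $k\ge0$, $\xi\in W^{1,p}$ for some $p>2$, and $\xi(0)\ne0$.*

*Proof.* Put $(a,b)^*=(-\bar b,\bar a)$ and let $\mathcal C$ be the Cauchy transform. Let $\chi$ be a cutoff function in a chart, and let $U_1$ equal $U$ on its support and zero elsewhere. Then $\chi\psi$ is a fixed point of

$$\xi\longmapsto\mathcal C(U_1\xi^*)+\mathcal C(\chi_{\bar z}\psi).$$

The transform $\mathcal C$ maps $L^{4/3}$ to $L^4$ and $L^{8/5}$ to $L^8$. If the support of $\chi$ is small, then so is $\|U_1\|_2$, and the map is a contraction both of $L^4$ and of $L^4\cap L^8$. Hence $\psi\in L^8$. Then $\psi_{\bar z}\in L^{8/3}$, so $\psi$ is Hölder continuous, and Schauder estimates give smoothness.

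The second statement is the Carleman similarity principle [9]: a solution of a system $\psi_{\bar z}=A\psi$ with bounded $A$ is locally an invertible $W^{1,p}$ matrix times a holomorphic vector. □

THEOREM 3. *Let $\psi=(a,b)$ be a solution.*

(i) *The map $X=\operatorname{Re}\int(a^2-b^2,\,i(a^2+b^2),\,2ab)\,dz$ is a branched conformal immersion of the universal cover of $M$, with metric $|\psi|^4|dz|^2$ and mean curvature one. Deck transformations change $X$ by translations.*

(ii) *The Gauss map $G=b/a$ is a smooth harmonic map $M\to S^2$, and it is not holomorphic.*

(iii) *The quadratic differential $Q=(ab_z-ba_z)\,dz^2$ is holomorphic. It vanishes identically exactly when $G$ is antiholomorphic, and in that case $E(\psi)=4\pi\deg\overline G$.*

*Proof of (i):* Let $\omega\,dz$ be the integrand. By (2.2),

$$\omega_{\bar z}=|\psi|^4N,\qquad N=|\psi|^{-2}\bigl(-2\operatorname{Re}a\bar b,\ 2\operatorname{Im}a\bar b,\ |a|^2-|b|^2\bigr).$$

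This is real, so $\operatorname{Re}(\omega\,dz)$ is a closed form on $M$. Since $\omega$ is null and $|\omega|^2=2|\psi|^4$, the map $X$ is conformal with the stated metric. Finally $N$ is a unit vector and $4X_{z\bar z}=2|\psi|^4N$, so the mean curvature is one.

*Proof of (ii):* The map $G$ is a stereographic projection of $N$, so it is harmonic off the zeros of $\psi$ [16]. By Lemma 2 these zeros are isolated, and near them $G$ is continuous with finite energy. They are therefore removable [17]. Moreover

$$G_{\bar z}=U|\psi|^2/a^2,\qquad G_z=(ab_z-ba_z)/a^2,\tag{3.3}$$

so $G$ is not holomorphic.

*Proof of (iii):* Equation (2.2) gives $(|\psi|^2)_z=\bar aa_z+\bar bb_z$, and then

$$(ab_z-ba_z)_{\bar z}=U_z|\psi|^2-U(|\psi|^2)_z=0.$$

By (3.3), $Q\equiv0$ exactly when $\overline G$ is meromorphic. Its spherical area density is then $4|G_{\bar z}|^2/(1+|G|^2)^2=|\psi|^4$. □

The sphere has no holomorphic quadratic differentials, so the energy of a solution on the sphere is a positive multiple of $4\pi$.

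## 4 Concentration of energy

The argument of this section follows Struwe [18]. A fuller result for Dirac equations is due to Isobe [11].

An approximate solution is bounded in $W^{1,4/3}$. Passing to a subsequence, we may assume that it converges to some $\psi_\infty$ weakly in $W^{1,4/3}$ and strongly in $L^p$ for $p<4$. We may also assume that $|\psi_j|^4dA$ converges weakly to a measure $\mu$. The limit $\psi_\infty$ is zero or a solution, and $E(\psi_\infty)\le\mu(M)$.

LEMMA 4. *If $\psi_\infty=0$, then $\mu$ is a finite sum of point masses, each at least $C_0^{-2}$.*

*Proof.* Suppose $\mu(\{p\})<C_0^{-2}$. Choose a cutoff $\chi$ in a chart, equal to one near $p$, with $\mu(\operatorname{supp}\chi)<C_0^{-2}$. By (2.1) and Hölder's inequality,

$$\|\chi\psi_j\|_4\le C_0\Bigl(\int_{\operatorname{supp}\chi}|\psi_j|^4\Bigr)^{1/2}\|\chi\psi_j\|_4+o(1).$$

Thus $\chi\psi_j\to0$ in $L^4$, and $\mu$ vanishes near $p$. □

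THEOREM 5.

(i) *If $M$ is the sphere, then $\mu(M)$ is an integer multiple of $4\pi$.*

(ii) *For any $M$, if $\psi_\infty=0$ then $\mu=4\pi(\delta_{q_1}+\dots+\delta_{q_k})$ for some $k\ge0$ and some points $q_i$, not necessarily distinct.*

*Proof of (i):* Assume $\mu(M)>0$, and fix $0<d<\min(\mu(M),C_0^{-2})$. Definition 1 is conformally invariant. After translating and dilating each $\psi_j$ in $\mathbb C$, we may therefore assume that the largest energy in a disk of radius one equals $d$ and is attained in the unit disk.

The weak limit $\psi_\infty$ of the new sequence is not zero. Otherwise, by Lemma 4, the new limit measure would vanish on $\mathbb C$, whereas it gives mass at least $d$ to the closed unit disk.

Put $w_j=\psi_j-\psi_\infty$. Since $\psi_\infty$ is smooth and $w_j\to0$ in $L^3$,

$$|\psi_j|^2\psi_j-|w_j|^2w_j-|\psi_\infty|^2\psi_\infty\to0\ \text{ in }L^{4/3},\qquad E(\psi_j)-E(w_j)\to E(\psi_\infty).$$

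So $w_j$ is an approximate solution whose limiting energy is smaller by a positive multiple of $4\pi$. After finitely many repetitions the limiting energy is zero.

*Proof of (ii):* Let $p$ be an atom of $\mu$. Choose a cutoff $\chi$ equal to one near $p$, supported in a coordinate disk containing no other atom. Away from the atoms, $\psi_j\to0$ locally in $L^4$. Hence $\chi\psi_j$, extended by zero, is an approximate solution on the sphere, and its energy tends to $\mu(\{p\})$. Now apply (i). □

# Part II
**The Variational Problem**

## 5 Bubbles and their interaction

This part proves a criterion for the existence of a solution of energy less than $4\pi n$. Section 6 introduces a functional $J$ whose critical values are energies of solutions. Section 7 builds a family of $n$-bubble configurations on which $J<4\pi n$, starting from suitable meromorphic sections. Section 8 shows that such a family forces a solution. In this part $g\ge1$.

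## 6 The dual functional

As in [2] and [11], we take $D\psi$ rather than $\psi$ as the variable.

DEFINITION 6. *For $\varphi=D\Psi\in\mathcal X$ put $B(\varphi)=\langle\Psi,\varphi\rangle$ and $m(\varphi)=\int|\varphi|^{4/3}dA$. On the hypersurface $\mathcal N=\{\varphi\in\mathcal X\mid B(\varphi)=1\}$ define*

$$J(\varphi)=m(\varphi)^3,\qquad \mu_\varphi=m(\varphi)^2\,|\varphi|^{4/3}dA.$$

The quadratic form $B$ is well defined and bounded, so $\mathcal N$ is a closed smooth hypersurface of $\mathcal X$. The function $J$ is $C^1$ and has a positive lower bound, and its sublevel sets are bounded. The measure $\mu_\varphi$ has total mass $J(\varphi)$. On bounded sets it is a uniformly continuous function of $\varphi$, in total variation.

Let $\mathcal D_k$ be the set of measures $4\pi(\delta_{q_1}+\dots+\delta_{q_k})$ on $M$.

LEMMA 7. *Suppose there is no solution of energy less than $4\pi n$.*

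(i) *If $\varphi_j\in\mathcal N$ satisfy $J(\varphi_j)\to c<4\pi n$ and $\|dJ(\varphi_j)\|\to0$, then $c=4\pi k$ for an integer $k\ge1$, and a subsequence of $\mu_{\varphi_j}$ converges to an element of $\mathcal D_k$.*

(ii) *There is a continuous semiflow $\eta_s$ $(s\ge0)$ on $\{J<4\pi n\}$ with speed at most $2\|dJ\|$, along which $\frac{d}{ds}J\le-\|dJ\|^2$.*

(iii) *Let $0\le k\le n-1$, $c<4\pi(k+1)$ and $\tau>0$. For large $s$, $\eta_s$ maps $\{J\le c\}$ into $\{J<4\pi k+\tau\}$. In particular $J\ge4\pi$ on $\mathcal N$.*

*Proof of (i):* Write $m_j=m(\varphi_j)$ and $\varphi_j=D\Psi_j$. For $\xi\in\mathcal X$ the vector $\xi-\langle\Psi_j,\xi\rangle\varphi_j$ is tangent to $\mathcal N$ and has norm $O(\|\xi\|)$. Applying $dJ$ to it gives

$$\bigl\langle|\varphi_j|^{-2/3}\varphi_j-m_j\Psi_j,\ \xi\bigr\rangle=o(1)\|\xi\|.$$

By the Hahn–Banach theorem we can change $\Psi_j$ by an element of $\ker D$ so that $|\varphi_j|^{-2/3}\varphi_j-m_j\Psi_j\to0$ in $L^4$.

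Put $\psi_j=m_j^{3/2}\Psi_j$. Then $D\psi_j=m_j^{3/2}\varphi_j$, and $\psi_j=m_j^{1/2}|\varphi_j|^{-2/3}\varphi_j+o(1)$ in $L^4$. So $\psi_j$ is an approximate solution, and $|\psi_j|^4dA-\mu_{\varphi_j}\to0$. Its weak limit has energy at most $c$, hence is zero. Theorem 5(ii) now applies.

*Proof of (ii):* No $\mu_\varphi$ is atomic, so by (i) there are no critical points in $\{J<4\pi n\}$. By [15] this set carries a locally Lipschitz vector field $Z$ with $\|Z\|\le2\|dJ\|$ and $dJ(Z)\ge\|dJ\|^2$. The flow of $-Z$ decreases $J$ and has bounded speed, so it exists for all positive time.

*Proof of (iii):* By (i), $\|dJ\|$ has a positive lower bound on $\{4\pi k+\tau\le J\le c\}$. For the last statement take $k=0$ and $\tau<\inf J$. □

By (ii) and the Cauchy–Schwarz inequality, the flow line from $\varphi$ to $\eta_s\varphi$ satisfies

$$\text{length}\le2\sqrt{s\,\bigl(J(\varphi)-J(\eta_s\varphi)\bigr)}.\tag{6.4}$$

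## 7 Families of bubbles and the form $\Omega$

Fix a nonseparating simple closed curve in $M$, and a continuous map $\vartheta$ from $M$ to the unit circle which has degree one on it. Identify an annular neighborhood of the curve conformally with $\{|\operatorname{Im}z|<h\}/\mathbb Z$, oriented so that $\vartheta$ has degree one on horizontal circles.

Given $n\ge2$ and distinct heights $c_1,\dots,c_n\in(-h,h)$, let $T=(\mathbb R/\mathbb Z)^{n-1}$. For $t\in T$ put

$$p_i(t)=t_i+\sqrt{-1}\,c_i\quad(i<n),\qquad p_n=\sqrt{-1}\,c_n.$$

Thus $n-1$ of the points move on disjoint circles and the last is fixed. Let $z_i=z-p_i$ and $\chi_i=\chi(|z_i|)$. Here $\chi$ is a fixed cutoff equal to one near zero, with support so small that the $\chi_i$ always live on disjoint disks in the annulus.

Following [12], we pair sections with simple poles as follows.

DEFINITION 8. *Let $\sigma_1,\sigma_2$ be meromorphic sections of $S$ with at most simple poles at the $p_i$ and no other poles. Write their expansions at $p_i$ as*

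$$\sigma_1=(u_i/z_i+u_i'+\cdots)\sqrt{dz},\qquad \sigma_2=(v_i/z_i+v_i'+\cdots)\sqrt{dz}.$$

*Then $\Omega(\sigma_1,\sigma_2)=\sum_iu_i'v_i$.*

The residue theorem for the one-form $\sigma_1\sigma_2$ shows that $\Omega$ is skew-symmetric. We call $x_i=(u_i,v_i)$ the *residues* of the pair $\sigma=(\sigma_1,\sigma_2)$. Its *regular part* is the smooth spinor

$$\sigma'=\sigma-\sum_i\chi_i\,x_i/z_i,$$

whose value at $p_i$ is $(u_i',v_i')$.

The frame $\sqrt{dz}$, and with it $x_i$, may change sign when $t_i$ goes once around its circle. We regard $x_i$ as a section of the corresponding bundle over $T$. Let $\zeta_i$ be $1$ or $e^{\pi\sqrt{-1}\,t_i}$, whichever changes sign in the same way, and let $\zeta_n=1$.

DEFINITION 9. *An* attracting system of order $n$ *consists of heights $c_i$, a partition $\{1,\dots,n\}=I\sqcup I'$, and pairs $\sigma(t)=(\sigma_1,\sigma_2)$ as in Definition 8 for $t\in T$, such that*

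(i) *the residues are continuous in $t$, and so is the regular part in the $C^1$ topology;*

(ii) *$\sigma_1$ has poles only at points indexed by $I$, and $\sigma_2$ only at points indexed by $I'$;*

(iii) *$\Omega(\sigma_1,\sigma_2)=1$ for all $t$.*

We will replace each pole by a bubble. For $y=(u,v)\in\mathbb C^2\setminus\{0\}$ put $\lambda=|y|^2/2$ and

$$\psi_y(z)=\frac{(u\bar z+\lambda\bar v,\ \ v\bar z-\lambda\bar u)}{\lambda^2+|z|^2},\qquad \varphi_y=D\psi_y.\tag{7.5}$$

Direct calculation gives $|\psi_y|^2=2\lambda/(\lambda^2+|z|^2)$ and $\varphi_y=|\psi_y|^2\psi_y$, together with

$$\int_{\mathbb C}|\psi_y|^4=4\pi,\qquad \int_{\mathbb C}\varphi_y=2\pi(\bar v,-\bar u),\qquad \int_{\mathbb C}|z|^{1/2}|\varphi_y|=O(|y|^2).\tag{7.6}$$

Outside a fixed disk about the origin, $\psi_y=y/z+O(|y|^3)$, and the energy there is $O(|y|^4)$.

Given an attracting system, let $\Delta$ be the simplex $\{\alpha\in\mathbb R^n\mid\alpha_i\ge0,\ \sum\alpha_i=n\}$. For $(t,\alpha)\in T\times\Delta$ and small $\varepsilon>0$, set

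$$y_i=\frac{\varepsilon x_i+\varepsilon^3w_i}{\max(\alpha_i,\frac12)},\qquad w_i=\begin{cases}(0,\zeta_i)&i\in I,\\(\zeta_i,0)&i\in I'.\end{cases}$$

By Definition 9(ii), $y_i$ is never zero, even where $x_i$ vanishes. Since $\psi_{-y}=-\psi_y$, the formula

$$\Psi=\varepsilon\sigma'+\sum_i\alpha_i\chi_i\,\psi_{y_i}(z_i)$$

defines a smooth spinor depending continuously on $(t,\alpha)$. We will see that $B(D\Psi)>0$ for small $\varepsilon$. So there is a continuous map

$$f_\varepsilon:T\times\Delta\longrightarrow\mathcal N,\qquad f_\varepsilon(t,\alpha)=D\Psi\big/\sqrt{B(D\Psi)}.$$

Finally, put

$$F(\alpha)=\frac{(\sum\alpha_i^{4/3})^3}{(\sum\alpha_i^2)^2},\qquad \mu_0(t,\alpha)=4\pi F(\alpha)\,\frac{\sum\alpha_i^{4/3}\delta_{p_i}}{\sum\alpha_i^{4/3}}.$$

On a face of $\Delta$ with $k$ vertices, Hölder's inequality gives $F\le k$, with equality only at the barycenter. At that barycenter $\mu_0\in\mathcal D_k$.

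THEOREM 10.

(i) *As $\varepsilon\to0$, we have $J\circ f_\varepsilon\to4\pi F$, and $\mu_{f_\varepsilon}\to\mu_0$ weakly, both uniformly on $T\times\Delta$.*

(ii) *For small $\varepsilon$, we have $J\circ f_\varepsilon<4\pi n$ on all of $T\times\Delta$.*

*Proof.* Let $\rho=\varepsilon^3$ if every $\alpha_i\ge\frac12$, and $\rho=\varepsilon$ otherwise. Then $y_i=O(\varepsilon)$ and $\alpha_iy_i-\varepsilon x_i=O(\rho)$. Off the poles we may write

$$\Psi=\varepsilon\sigma+\sum_i\chi_i\bigl(\alpha_i\psi_{y_i}-\varepsilon x_i/z_i\bigr).$$

There $D$ annihilates $\sigma$ and $x_i/z_i$. On the support of $d\chi_i$ the term in parentheses is $O(\rho)$. Hence, uniformly on $M$,

$$D\Psi=\sum_i\alpha_i\chi_i\varphi_{y_i}+O(\rho).\tag{7.7}$$

The summands have disjoint supports, so

$$m(D\Psi)=4\pi\sum\alpha_i^{4/3}+O(\rho),\qquad B(D\Psi)=4\pi\sum\alpha_i^2+\varepsilon\sum\alpha_i\langle\chi_i\sigma',\varphi_{y_i}\rangle+O(\rho).$$

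Extend $\chi_i\sigma'$ by zero to the $z_i$-plane. It differs from its value at the origin by $O(|z_i|^{1/2})$. So by (7.6) the middle term of $B(D\Psi)$ equals

$$2\pi\varepsilon^2\operatorname{Re}\sum_i(u_i'v_i-v_i'u_i)+O(\rho)=2\pi\varepsilon^2\operatorname{Re}\bigl(\Omega(\sigma_1,\sigma_2)-\Omega(\sigma_2,\sigma_1)\bigr)+O(\rho).$$

By skew-symmetry this is $4\pi\varepsilon^2+O(\rho)$. Thus $B(D\Psi)>0$, and

$$J\circ f_\varepsilon=\frac{m(D\Psi)^3}{B(D\Psi)^2}=4\pi F(\alpha)\Bigl(1+\frac{\varepsilon^2}{\sum\alpha_i^2}\Bigr)^{-2}+O(\rho).\tag{7.8}$$

Statement (i) follows from (7.7) and (7.8), because $|\varphi_y|^{4/3}dA\to4\pi\delta_0$ as $y\to0$.

For (ii), first suppose every $\alpha_i\ge\frac12$. Then (7.8) is at most $4\pi n-c\varepsilon^2+O(\varepsilon^3)$ for some $c>0$. On the rest of $\Delta$, the function $F$ is bounded above by a constant less than $n$, and (i) suffices. □

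## 8 The topological argument

THEOREM 11. *If there is an attracting system of order $n$, then there is a solution of energy less than $4\pi n$.*

*Proof.* Suppose there is no such solution, so that Lemma 7 applies. We adapt the induction of Bahri and Coron [5], using singular cohomology with rational coefficients.

For nonempty $L\subset\{1,\dots,n\}$ let $\Delta_L$ be the corresponding face of $\Delta$. Let $P_k$ be the union of the sets $T\times\Delta_L$ with $\#L=k$. Thus $P_0=\emptyset$ and $P_n=T\times\Delta$.

**Step 1: Neighborhoods of the concentrated configurations**

Let $1\le k\le n-1$. The finite positive measures on $M$ form a metrizable space in the weak topology, and $\mathcal D_k$ is a compact subset. By Tietze's theorem there is a continuous complex function $\Theta_k$ on this space with

$$\Theta_k\Bigl(4\pi\sum_{i=1}^k\delta_{q_i}\Bigr)=\prod_{i=1}^k\vartheta(q_i).$$

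For $\#L=k$, choose a closed ball $C_L$ about the barycenter in the interior of $\Delta_L$, so small that

$$\Bigl|\Theta_k(\mu_0)-\prod_{i\in L}\vartheta(p_i)\Bigr|\le\tfrac12\quad\text{on }T\times C_L.$$

When $k=1$, the ball $C_L$ is the vertex itself and has empty boundary.

For $0<\tau<2\pi$ define the open sets

$$W_k=\{J<4\pi(k+1)-\tau\},\qquad V_k=\{\varphi\in W_k\mid\Theta_k(\mu_\varphi)\ne0\},\qquad Y_k=W_{k-1}\cup V_k.$$

The set $W_0$, defined by the same formula, is empty by Lemma 7(iii).

We claim that if $\tau$ is small enough, and then $\varepsilon$ is small enough, the following hold for $f=f_\varepsilon$ and $1\le k\le n-1$.

(a) For $s\ge1$, $\eta_s$ maps $\{J<4\pi k+\tau\}$ into $Y_k$.

(b) We have $J\circ f<4\pi k+\tau$ on $P_k$, and $\eta_sf(P_k)\subset Y_k$ for all $s\ge0$.

(c) For $\#L=k$, the map $f$ sends $T\times(\Delta_L\setminus\operatorname{int}C_L)$ into $W_{k-1}$, and $|\Theta_k(\mu_f)-\prod_{i\in L}\vartheta(p_i)|<1$ on $T\times C_L$.

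Statement (c) and the first half of (b) follow from Theorem 10(i). Since the flow decreases $J$, it is enough to prove (a) for $s=1$ and the second half of (b) for $s\le1$.

If either fails, there are $\tau_j\to0$, points $\varphi_j$ and times $s_j\le1$ with

$$J(\varphi_j)<4\pi k+\tau_j,\qquad J(\eta_{s_j}\varphi_j)\ge4\pi k-\tau_j,\qquad \Theta_k(\mu_{\eta_{s_j}\varphi_j})=0.$$

By (6.4) the lengths of these flow lines tend to zero.

In case (a) we have $s_j=1$, so each flow line contains a point where $\|dJ\|^2\le2\tau_j$. Lemma 7(i) applies to these points. In case (b) we may take $\varphi_j=f_{\varepsilon_j}(t^j,\alpha^j)$ with $(t^j,\alpha^j)\in P_k$ and $\varepsilon_j\to0$. Then $F(\alpha^j)\to k$, so a subsequence of $\alpha^j$ tends to the barycenter of a face with $k$ vertices, and Theorem 10(i) applies.

In both cases a subsequence of $\mu_{\eta_{s_j}\varphi_j}$ converges to an element of $\mathcal D_k$. This is impossible, because $|\Theta_k|=1$ on $\mathcal D_k$. The claim is proved.

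Fix such $\tau$ and $\varepsilon$, with $\varepsilon$ also small enough for Theorem 10(ii). By (b), $f(P_k)\subset W_k$ for $k\le n-1$.

**Step 2: A sequence of cohomology classes**

The map $\varphi\mapsto\Theta_k(\mu_\varphi)$ sends $V_k$ to $\mathbb C\setminus\{0\}$. Let $o_k\in H^1(V_k)$ be the pullback of the standard generator. By excision,

$$H^*(Y_k,W_{k-1})\cong H^*(V_k,V_k\cap W_{k-1}),$$

so cup product with $o_k$ acts on $H^*(Y_k,W_{k-1})$.

By Lemma 7(iii) and (a), for large $R$ the map $\eta_R$ sends $(W_k,W_{k-1})$ into $(Y_k,W_{k-1})$. Define an operator of degree one on $H^*(W_k,W_{k-1})$ by

$$\Lambda_k\beta=\eta_R^*\bigl(o_k\cup\beta|_{Y_k}\bigr).$$

With $\delta$ the connecting homomorphism of a triple, define $\theta_k\in H^{2k-1}(W_k,W_{k-1})$ by

$$\theta_1=\Lambda_1(1),\qquad \theta_k=\Lambda_k(\delta\theta_{k-1})\quad(2\le k\le n-1).$$

**Step 3: Their pullbacks**

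By the Künneth formula,

$$H^*(P_k,P_{k-1})=\bigoplus_{\#L=k}H^*(T)\otimes e_L.$$

Here $e_L=e_{i_1}\wedge\dots\wedge e_{i_k}$ is the simplicial cochain of degree $k-1$ dual to the face $L=\{i_1<\dots<i_k\}$. The connecting homomorphism is

$$\delta(\gamma\otimes e_L)=\pm\sum_{j\notin L}\gamma\otimes e_j\wedge e_L,\tag{8.9}$$

with a sign depending only on the degrees. Let $\xi_i\in H^1(T)$ be the class of $dt_i$ for $i<n$, let $\xi_n=0$, and put $\xi_L=\xi_{i_1}\cdots\xi_{i_k}$.

We show that $f^*\Lambda_k\beta$ is obtained from $f^*\beta$ by multiplying its $L$-component by $\sum_{i\in L}\xi_i$. By (b), the maps $f$ and $\eta_Rf$ are homotopic as maps $(P_k,P_{k-1})\to(Y_k,W_{k-1})$. Hence

$$f^*\Lambda_k\beta=f^*(o_k\cup\beta|_{Y_k}).$$

By (c) and excision, the $L$-component may be computed on $(T\times C_L,\,T\times\partial C_L)$. The map $f$ sends this pair into $(V_k,V_k\cap W_{k-1})$. On $T\times C_L$ the function $\Theta_k(\mu_f)$ is homotopic in $\mathbb C\setminus\{0\}$ to $\prod_{i\in L}\vartheta(p_i)$. So $o_k$ pulls back to $\sum_{i\in L}\xi_i$, as required.

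It follows by induction that

$$f^*\theta_k=\pm\,k!\sum_{\#L=k}\xi_L\otimes e_L.\tag{8.10}$$

For $k=1$ this holds because $f^*1=\sum1\otimes e_i$. For the inductive step, apply (8.9) and then multiply the term $\xi_L\otimes e_j\wedge e_L$ by $\xi_j+\sum_{i\in L}\xi_i$. The result is

$$\xi_j\xi_L\otimes e_j\wedge e_L=\xi_{L\cup\{j\}}\otimes e_{L\cup\{j\}},$$

and each set with $k$ elements arises in $k$ ways.

**Step 4: The contradiction**

Since $\xi_n=0$, equations (8.9) and (8.10) give

$$\delta f^*\theta_{n-1}=\pm(n-1)!\ \xi_1\cdots\xi_{n-1}\otimes e_1\wedge\dots\wedge e_n\ne0$$

in $H^*(P_n,P_{n-1})$.

On the other hand, the maximum of $J\circ f$ on $P_n$ is less than $4\pi n$ by Theorem 10(ii). By Lemma 7(iii), for large $s$ the map $\eta_sf$ sends $(P_n,P_{n-2})$ into $(W_{n-1},W_{n-2})$. Its restriction to $(P_{n-1},P_{n-2})$ is homotopic to $f$. So $f^*\theta_{n-1}$ is the restriction of a class in $H^*(P_n,P_{n-2})$, and exactness gives $\delta f^*\theta_{n-1}=0$. This is the desired contradiction. □

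# Part III
**Existence Theorems**

## 9 Sections with prescribed residues

It remains to construct attracting systems. The lemma below identifies the possible residues. Section 10 treats the case $\mathcal H=0$, section 11 treats the general case, and section 12 gives the application to harmonic maps.

Keep the notation of section 7. For $I\subset\{1,\dots,n\}$ and $t\in T$ let

$$A_I(t)=\Bigl\{u\in\mathbb C^I\ \Big|\ \sum_{i\in I}u_i\,s(p_i)=0\text{ for all }s\in\mathcal H\Bigr\},$$

with the same convention about the sign of $\sqrt{dz}$.

LEMMA 12.

(i) *Each $u\in A_I(t)$ is the vector of residues of a meromorphic section $\sigma[u]$ of $S$, with at most simple poles at the $p_i$ $(i\in I)$ and no other poles. It can be chosen so that its regular part depends continuously on $(t,u)$ in the $C^1$ topology.*

(ii) *If $\#I\ge g$, then $A_I$ is a complex vector bundle over $T$ of rank $\#I-\dim\mathcal H$.*

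*Proof of (i):* The regular part must solve

$$\bar\partial\sigma'=-\sum_{i\in I}(\bar\partial\chi_i)\,\frac{u_i}{z_i}\sqrt{dz}.$$

By Serre duality this is solvable exactly when the right side pairs to zero with every holomorphic section $s$ of $K\otimes S^{-1}\cong S$. By Cauchy's formula the pairing is a constant multiple of $\sum u_is(p_i)$. Take the solution orthogonal to $\mathcal H$ in a fixed $L^2$ product. Elliptic estimates give the continuity.

*Proof of (ii):* A nonzero element of $\mathcal H$ has at most $g-1$ zeros. So evaluation at the points indexed by $I$ is injective on $\mathcal H$ for every $t$, and $A_I(t)$ is the annihilator of its image. □

## 10 Spin structures without holomorphic sections

THEOREM 13. *If $\mathcal H=0$, there is a smooth solution of energy less than $8\pi$.*

*Proof.* If $g=0$, the spinor (7.5) extends smoothly over $\infty$ and has energy $4\pi$.

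If $g\ge1$, take $n=2$, $I=\{2\}$ and $I'=\{1\}$. Choose any height $c_2$, and let $\sigma_1$ have residue one at the fixed point $p_2$. Choose $c_1\ne c_2$ so that the circle at height $c_1$ misses the finitely many zeros of $\sigma_1$. Let $\sigma_2$ have residue $1/\sigma_1(p_1)$ at the moving point $p_1$.

Then $\Omega(\sigma_1,\sigma_2)=1$, so this is an attracting system of order two. Apply Theorem 11 and Lemma 2. □

## 11 Arbitrary spin structures

THEOREM 14. *For every compact Riemann surface $M$ of genus $g$ and every spin structure on $M$, the equation $D\psi=|\psi|^2\psi$ has a smooth solution with*

$$0<E(\psi)<4\pi(3g+2).$$

*This solution defines a branched conformal immersion of the universal cover of $M$ into $\mathbb R^3$, with mean curvature one and translational periods, whose fundamental domain has area $E(\psi)$.*

*Proof.* By Theorem 13 we may assume $\mathcal H\ne0$, and so $g\ge1$. Clifford's theorem applied to $S$ gives $2\dim\mathcal H\le g+1$.

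Take $n=3g+2$, any distinct heights, and

$$I'=\{1,\dots,2g+1\},\qquad I=\{2g+2,\dots,3g+2\}.$$

The set $I$ has $g+1$ elements, one of which labels the fixed point. So $A_I$ is pulled back from a torus of dimension $g$. Its real rank is

$$2(g+1-\dim\mathcal H)\ge g+1.$$

Hence it has a continuous section $u$ with no zeros. Put $\sigma_1=\sigma[u]$.

For each $t$ consider the linear function

$$\ell_t(v)=\Omega(\sigma_1,\sigma[v])=\sum_{j\in I'}\sigma_1(p_j)\,v_j,\qquad v\in A_{I'}(t).$$

Suppose $\ell_t=0$. Then the vector $(\sigma_1(p_j))_{j\in I'}$ annihilates $A_{I'}(t)$, so it equals $(s(p_j))_{j\in I'}$ for some $s\in\mathcal H$. The section $\sigma_1-s$ therefore vanishes at $2g+1$ distinct points.

This section is not identically zero, because $u(t)\ne0$. It has at most $g+1$ poles, all simple, and $\deg S=g-1$. So it has at most $2g$ zeros, which is a contradiction.

Thus $\ell_t\ne0$ for every $t$. Let $v(t)$ be the vector of least length in $A_{I'}(t)$ with $\ell_t(v)=1$. It is continuous in $t$, and $\sigma_2=\sigma[v]$ completes an attracting system of order $3g+2$. Theorem 11, Lemma 2 and Theorem 3(i) finish the proof. □

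## 12 Harmonic maps to the sphere

Eells and Wood [8] showed that a harmonic map $M\to S^2$ whose degree is at least $g$ in absolute value is holomorphic or antiholomorphic. Lemaire [13] constructed other harmonic maps for specially chosen conformal structures. The bound in Theorem 13 produces one for every conformal structure.

THEOREM 15. *Every compact Riemann surface of positive genus admits a smooth harmonic map to the round sphere which is neither holomorphic nor antiholomorphic.*

*Proof.* By Riemann's theorem, a spin structure has $\mathcal H=0$ exactly when its theta constant is nonzero, and the theta constants of $M$ do not all vanish [14]. Choose such a spin structure, and let $\psi$ be the solution given by Theorem 13.

By Theorem 3(ii) its Gauss map $G$ is harmonic and not holomorphic. If $G$ were antiholomorphic, Theorem 3(iii) would give $4\pi\deg\overline G=E(\psi)<8\pi$. Then $\overline G$ would be a meromorphic function of degree one, which is impossible in positive genus. □
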